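\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in,a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\RR{\mathbb{R}}
\newcommand\Af{\mathbb{A}_f}
\newcommand\cA{\mathcal{A}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cS{\mathcal{S}}
\newcommand\bfe{\mathbf{e}}
\newcommand\rO{\mathrm{O}}
\newcommand\SO{\mathrm{SO}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Mp{\mathrm{Mp}}
\newcommand\Spin{\mathrm{Spin}}
\newcommand\Sh{\mathrm{Sh}}
\newcommand\Cl{\mathrm{Cl}}
\newcommand\Cusp{\mathrm{Cusp}}
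\newcommand\Mod{\mathrm{Mod}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\title[Weyl vectors and Baily--Borel cusps]{Weyl vectors, Borcherds products and the zero-dimensional cusps of Baily--Borel compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local--global principle for Borcherds products. On an orthogonal Shimura variety of dimension at least five, a Heegner divisor is $\QQ$-Cartier at a zero-dimensional cusp if and only if a multiple of it agrees near that cusp with the divisor of a global Borcherds product.

This rests on a converse theorem for Borcherds' theta lift to hyperbolic space, valid for every even Lorentzian lattice of rank at least five. In particular, if the reflection group of such a lattice has a Weyl vector, then it comes from a weakly holomorphic modular form. This was suggested by Borcherds, and Barnard proved it under a spectral conjecture and restrictions on the lattice. The main step is to show that Fourier coefficients detect every submodule of a space of coinvariants of the Weil representation.
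\end{abstract}

\maketitle

\section{Introduction}

\subsection{Local and global Borcherds products}
Let $M$ be an even lattice of signature $(2,n)$. Let $\Sh(M)$ be the quotient of the type IV domain $\mathbf D$ by the stable orthogonal group, and let $\overline{\Sh}(M)$ be its Baily--Borel compactification. Borcherds \cite{Bo98} constructed modular forms on $\Sh(M)$ with zeros and poles on Heegner divisors. Bruinier and Freitag \cite{BF01} found local versions of these products along the boundary curves. With their help, Huang, Li, M\"uller and Ye \cite{HLMY} proved that $\overline{\Sh}(M)$ has Picard number one for lattices of K3 type with $n>8$. Li and Ye \cite{LY} extended this to all congruence quotients with $n\geq10$. Thus a divisor which is $\QQ$-Cartier along the \emph{whole} boundary comes from a modular form.

Most uses of a Borcherds product involve only its expansion at \emph{one} zero-dimensional cusp, since that is where Weyl vectors and denominator formulas live. It is therefore natural to ask which divisors near such a cusp come from a global product. We show that there is no obstruction apart from the local one.

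Put $Q(v)=-\frac12\ip vv$. A \emph{datum} for an even lattice $L$ is a finitely supported family $a(m,\gamma)=a(m,-\gamma)\in\QQ$, indexed by $\gamma\in L^\vee/L$ and positive $m\in Q(\gamma)+\ZZ$. It defines a function on $L\otimes\QQ$ by
\[
\mu_a(v)=a(Q(v),v+L)\quad\text{if }v\in L^\vee\text{ and }Q(v)>0,\qquad \mu_a(v)=0\quad\text{otherwise}.
\]
For a datum of $M$, the Heegner divisor $H_a=\frac12\sum_w\mu_a(w)\,w^\perp$ on $\mathbf D$ descends to a $\QQ$-divisor on $\overline{\Sh}(M)$.

\begin{theorem}\label{thm:cusp}
Let $M$ be any even lattice of signature $(2,n)$ with $n\geq5$. Let $c$ be a zero-dimensional cusp, and let $z=x+iy$ be a tube domain coordinate at $c$. For a datum $a$, the following are equivalent.
\begin{enumerate}
\item $H_a$ is $\QQ$-Cartier at $c$.
\item There are an integer $\nu>0$ and a Borcherds product $\Psi$, attached to a sublattice of finite index in $M$, such that $\operatorname{div}\Psi=\nu H_a$ on the region $\ip yy\gg0$.
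\end{enumerate}
If these hold and $a\geq0$, then $\Psi$ can be chosen holomorphic on all of $\mathbf D$.
\end{theorem}

For split lattices, one point controls the whole class group. Let $\lambda$ be the Hodge class.

\begin{corollary}\label{cor:pic}
Suppose that $n\geq5$ and that $M$ splits two hyperbolic planes. Let $c$ be the cusp given by an isotropic vector in one of them. Then
\[
0\to\QQ\lambda\to\Cl_\QQ(\overline{\Sh}(M))\to\Cl_\QQ(\mathcal O_{\overline{\Sh}(M),c})\to0
\]
is exact. In particular, every nonzero effective divisor that misses $c$ is ample.
\end{corollary}

For lattices of K3 type with $n>8$, this can also be read off from the proof in \cite{HLMY}. The corollary removes their local condition and lowers the bound on $n$.

\subsection{The converse theorem in hyperbolic space}
Let $L$ be an even lattice of signature $(1,n-1)$. Put $V=L\otimes\QQ$, and let $C\subset V_\RR$ be a positive cone.

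\begin{definition}
A \emph{Weyl function} for a datum $a$ of $L$ is a function $P\colon C\to\RR$, invariant under a subgroup of finite index in $\rO^+(L)$, such that
\[
P(y)+\frac14\sum_{v\perp y_0}\mu_a(v)\,|\ip vy|
\]
is linear in $y$ near $y_0$, for every $y_0\in C$.
\end{definition}

On each chamber $P=\ip\rho\cdot$, and $\rho$ is the Weyl vector of that chamber. A datum has at most one Weyl function, since an invariant linear function is zero. Hence $P$ is invariant under the stable orthogonal group $\Gamma_L\subset\rO^+(L)$.

Let $\Mod^!(L)$ be the space of weakly holomorphic modular forms of weight $1-\frac n2$ and type $\rho_L$. The \emph{principal part} of $F\in\Mod^!(L)$ is $a(m,\gamma)=c_F(-m,\gamma)$. By \cite[Thms.~6.2 and 10.3]{Bo98}, the suitably normalized singular theta lift of $F$ is a Weyl function for its principal part. We call it the \emph{Borcherds lift} of $F$. Our main result is the converse.

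\begin{theorem}\label{thm:main}
Let $L$ be any even lattice of signature $(1,n-1)$ with $n\geq5$. Let $a$ be a datum with a Weyl function $P$.
\begin{enumerate}
\item $P$ is the Borcherds lift of a form in $\Mod^!(L)$ with rational coefficients.
\item There are a sublattice $L'$ of finite index and a form in $\Mod^!(L')$ with rational coefficients whose principal part $a'$ satisfies $\mu_{a'}=\mu_a$. If $a\geq0$, we can take $a'\geq0$.
\item If $L\otimes\ZZ_p$ splits a hyperbolic plane for every $p$, then $a$ itself is a principal part.
\end{enumerate}
\end{theorem}

Converse theorems in signature $(2,n)$ are due to Bruinier \cite{Br02,Br14}. There one starts from a global modular form. Here one starts only from its wall-crossing data at a cusp.

\subsection{Reflection groups and Kac--Moody algebras}
Let $\Delta\subset V$ be a nonempty reduced system of real roots, stable under its reflection group $W$. Fix a chamber. A \emph{Weyl vector} for $\Delta$ is a vector $\rho$ with $\ip\rho\alpha=Q(\alpha)$ for all simple roots $\alpha$.

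Borcherds \cite{Bo00} gave extensive evidence that interesting Lorentzian reflection groups come from modular forms whose lifts are singular along the mirrors. Barnard \cite{Ba03} studied this conjecture for groups with a Weyl vector. His proof assumes a conjecture of Burger, Li and Sarnak. Its last step, from the vanishing of a theta lift to the vanishing of a cusp form, does not apply to all lattices.

\begin{corollary}\label{cor:refl}
Let $L$ be an even Lorentzian lattice of rank $n\geq5$.
\begin{enumerate}
\item If the system of all primitive roots of $L$ has a Weyl vector $\rho$, then some $F\in\Mod^!(L)$ has a Borcherds lift with Weyl vector $\rho$ that is singular exactly along the mirrors.
\item Suppose that $\Delta\subset L$ has finitely many norms, is defined by congruence conditions in each norm, and has a Weyl vector $\rho$. Then for some $\nu>0$, some $L'\subset L$ and some $F\in\Mod^!(L')$ with integral coefficients, the product
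\[
\bfe(\nu\ip\rho z)\prod_{\alpha\in\Delta_+}\bigl(1-\bfe(\ip\alpha z)\bigr)^{\nu}\prod_{0\neq\beta\in L'^\vee\cap\overline C}\bigl(1-\bfe(\ip\beta z)\bigr)^{c_F(-Q(\beta),\beta)}
\]
extends to a holomorphic modular form on $\rO(2,n)$.
\end{enumerate}
Part \textup{(2)} applies to the real roots of every symmetrizable hyperbolic Kac--Moody algebra of rank at least five.
\end{corollary}

\begin{remark}[Limits of the results]
For $\nu=1$, a product as in (2) is an automorphic correction in the sense of Gritsenko and Nikulin \cite{GN98}. In general we control neither $\nu$ nor the zeros away from the cusp. So we do not prove their arithmetic mirror symmetry conjecture, which asks for a reflective form. We also do not treat rank four. In rank three, piecewise polynomial lifts are tied to the vanishing of central $L$-values \cite{EGKR,MMRW}, and the problem has a different nature.
\end{remark}

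\subsection{The proof strategy}
A datum $a$ determines a cusp form $f_a$, which vanishes exactly when $a$ is a principal part. The existence of a Weyl function need not force $f_a=0$. We therefore work with the class of $f_a$ in a space $\cQ$ of coinvariants, which collects all levels and carries an action of $\rO(V)(\Af)$. There are three steps.
\begin{enumerate}
\item (Analysis) A Weyl function equals a Green function, and this forces certain Fourier coefficients to vanish. The comparison is Barnard's idea. We need only the positivity of the Laplacian to carry it out.
\item (Injectivity) A submodule of $\cQ$ without Fourier coefficients is zero. Locally, such a submodule is fixed by the spin group, while a torus element acts on it with eigenvalues of modulus less than one.
\item (Duality) The vanishing of the class produces a weakly holomorphic form at a deeper level, which we then descend to $L$.
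\end{enumerate}

\subsection{Organization of the paper}
Section \ref{sec2} introduces $\cQ$ and its Fourier functionals. Sections \ref{sec3}, \ref{sec4} and \ref{sec5} carry out the three steps. Section \ref{sec6} proves Theorem \ref{thm:cusp} and the corollaries.

\subsection*{Notations and conventions}
\begin{itemize}
\item $\bfe(t)=e^{2\pi it}$, $k=1+\frac n2$, and $|v|=\sqrt{2Q(v)}$ when $Q(v)\geq0$. We assume $n\geq5$ throughout.
\item For $L$ of signature $(1,n-1)$ or $(2,n)$, $\Cusp(L)$ is the space of cusp forms of weight $k$ and type $\rho_L^*$. The space $\Mod^!(L)$ has weight $2-k$ in both cases.
\item $G=\SL_2$, $\mathbf n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, $N=\{\mathbf n(b)\}$ and $\mathbf m(s)=\operatorname{diag}(s,s^{-1})$.
\item $\psi$ is the character of $\Af/\widehat\ZZ$ with $\psi(r)=\bfe(-r)$ for $r\in\QQ$.
\end{itemize}

\section{Modular forms and the Weil representation}\label{sec2}

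\subsection{Principal parts}
For a datum $a$ and $f\in\Cusp(L)$, put $\ell_a(f)=\sum a(m,\gamma)c_f(m,\gamma)$.

\begin{theorem}[{\cite[Thm.~3.1]{Bo99}, \cite[Thm.~1.17]{Br02}, \cite{McG}}]\label{thm:serre}
A datum $a$ is the principal part of a form in $\Mod^!(L)$ if and only if $\ell_a=0$. This form is unique and has rational coefficients. Both $\Cusp(L)$ and $\Mod^!(L)$ have bases with integral coefficients.
\end{theorem}

\subsection{Coinvariants}
Let $\cG=\Mp_2(\Af)$. It contains the double cover $\Mp_2(\QQ)$ as a dense subgroup. Let $\cA$ be the space of scalar cusp forms of weight $k$ on congruence subgroups, and let $c_m(f)$ be the coefficient of $q^m$. The action $g f=f|_kg^{-1}$ of $\Mp_2(\QQ)$ extends to a smooth action of $\cG$, with
\[
c_m(\mathbf n(b)f)=\psi(bm)c_m(f),\qquad c_m(\mathbf m(s)f)=s^{-k}c_{s^2m}(f)\quad(s\in\QQ_{>0}).
\]
This action preserves the Petersson product $(\cdot,\cdot)$ normalized by volume. As an $\Mp_2(\QQ_p)$-module, $\cA$ is a direct sum of irreducible unitarizable representations. By the first formula, none of them has a nonzero $N(\QQ_p)$-fixed vector.

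The Weil representation $\omega_V$ of $\cG\times\rO(V)(\Af)$ on the Schwartz space $\cS(V(\Af))$ satisfies
\[
\mathbf n(b)\varphi(v)=\psi(bQ(v))\varphi(v),\qquad \mathbf m(s)\varphi(v)=\chi(s)|s|^{n/2}\varphi(sv),\qquad h\varphi=\varphi\circ h^{-1}.
\]
Here $|\chi|=1$, and $\chi=1$ on $\QQ_{>0}$. Let $\varphi_\gamma$ be the characteristic function of $\gamma+\widehat L$. An element $f=(f_\gamma)$ of $\Cusp(L)$ is the same as an $\Mp_2(\ZZ)$-equivariant map $\varphi_\gamma\mapsto f_\gamma$ from the span of the $\varphi_\gamma$ to $\cA$.

The action on $\omega_V\otimes\overline\cA$ factors through $G(\Af)$. Define
\[
\cQ=(\omega_V\otimes\overline\cA)_{G(\Af)},\qquad X_f=\sum_\gamma\varphi_\gamma\otimes\overline{f_\gamma}.
\]
Then $\cQ$ is a smooth representation of $\rO(V)(\Af)$, and $X_f$ is fixed by $G(\widehat\ZZ)$. For a datum $a$, define $f_a\in\Cusp(L)$ by $\ell_a(f)=\sum_\gamma(f_\gamma,f_{a,\gamma})$. Let $[a]\in\cQ$ be the class of $X_{f_a}$.

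A $\cG$-map $T\colon\omega_V\to\cA$ gives a form $T_L=(T\varphi_\gamma)_\gamma\in\Cusp(L)$. It also gives the invariant functional $\varphi\otimes\bar f\mapsto(T\varphi,f)$, whose value on $X_{f_a}$ is $\ell_a(T_L)$. Therefore
\begin{equation}\label{eq:pair}
[a]=0\quad\Longrightarrow\quad\ell_a(T_L)=0\ \text{ for all }T.
\end{equation}

\subsection{Fourier functionals}\label{ss:mixed}
By Meyer's theorem, $V=(\QQ e+\QQ e')\oplus V_0$, where $e,e'\in\overline C$ are isotropic and $\ip e{e'}=1$. The form $Q$ is positive definite on $V_0$. For $\xi\in V_0(\Af)$ put
\[
\beta_\xi(\varphi)=\int_{\Af}\varphi(re+\xi)\psi(-r)\,dr.
\]
Fourier transformation in $r$ gives the \emph{mixed model} $\omega_V\cong\cS(\Af^2)\otimes\omega_{V_0}$, in which $G$ acts linearly on $\Af^2$ (see \cite{Ra84,Ku86}). Evaluation at the origin is $\varphi\mapsto\int\varphi(re+\cdot)\,dr$. Evaluation at a suitable nonzero $N$-fixed vector is $\varphi\mapsto(\xi\mapsto\beta_\xi(\varphi))$. The same description holds over $\QQ_p$, and for any isotropic quadratic space.

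For $\xi\in V_0(\Af)$ with $m=Q(\xi)\in\QQ_{>0}$, define a functional on $\cQ$ by
\[
B_\xi(\varphi\otimes\bar f)=\int_{N(\Af)\backslash G(\Af)}\beta_\xi(g\varphi)\,\overline{c_m(gf)}\,dg.
\]
The integrand has compact support. Indeed,
\begin{equation}\label{eq:torus}
\beta_\xi(\mathbf m(s)\varphi)=\chi(s)|s|^{\frac n2-1}\int\varphi(re+s\xi)\psi(-r/s)\,dr
\end{equation}
vanishes unless $s\xi$ and $1/s$ lie in fixed compact sets.

The domain of integration is the disjoint union of the $G(\widehat\ZZ)$-orbits of $\mathbf m(s)$ for $s\in\QQ_{>0}$, and these have volume $s^2$. Suppose that $e$ is primitive in $L$ and that $0\neq\xi\in V_0$. With $j=1/s$ we obtain
\begin{equation}\label{eq:B}
B_\xi(X_f)=\sum_{j\geq1}j^{n-2}\sum_{\substack{\delta\in(L^\vee\cap e^\perp)/\ZZ e\\ j\delta\equiv\xi\bmod\QQ e}}\bfe(j\ip\delta{e'})\,\overline{c_f(Q(\delta),\delta)}.
\end{equation}
Rescaling $e$ by a positive rational number permutes the functionals $B_\xi$, $\xi\in V_0\setminus0$, up to nonzero constants.

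\section{Weyl functions as Green functions}\label{sec3}

Let $\mathbb H=\{y\in C:\ip yy=1\}$. This is hyperbolic space of dimension $n-1$. Let $\nabla^2\leq0$ be its Laplacian. Linear functions satisfy $\nabla^2u=(n-1)u$. On functions of $s=\ip vy/|v|$, the Laplacian is $(1+s^2)\partial_s^2+(n-1)s\partial_s$. Hence
\[
\Upsilon(s)=\kappa\int_s^\infty(t-s)(1+t^2)^{-\frac{n+1}2}\,dt
\]
satisfies the same equation. Choose $\kappa$ so that $\Upsilon'(0)=-\frac14$. Since $\Upsilon''$ is even, $\Upsilon(|s|)+\frac14|s|$ is real analytic. Put
\[
\Phi_a(y)=\sum_v\mu_a(v)\,|v|\,\Upsilon\bigl(|\ip vy|/|v|\bigr).
\]
For a primitive isotropic $e\in L\cap\overline C$, we use upper half-space coordinates
\begin{equation}\label{eq:coord}
y=\frac1h\bigl(e'+x+Q(x)e\bigr)+\frac h2e,\qquad x\in V_0\otimes\RR,\quad h>0.
\end{equation}

\begin{theorem}[{\cite[Thm.~2.14, Prop.~3.1]{Br02}}]\label{thm:bruinier}
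The series $\Phi_a$ converges locally uniformly. For large $h$,
\[
\Phi_a(y)=Ah+\frac{b(x)}h+A'h^{\frac n2-1}\sum_{0\neq\xi\in V_0}B_\xi([a])\,|\xi|^{-\frac n2}K_{\frac n2}(2\pi|\xi|h)\,\bfe(\ip\xi x),
\]
where $A$ and $A'\neq0$ are constants, $b$ is bounded, and $K_{n/2}$ is the Bessel function.
\end{theorem}

Let us explain the translation from \cite{Br02}; see also \cite{BS}. Up to a constant, $\Phi_a$ is the regularized lift of the harmonic Maass form with principal part $a$. By the pairing of \cite{BFu04}, the non-holomorphic coefficients of this form are a constant times $m^{1-k}\overline{c_{f_a}(m,\gamma)}$. Grouping the Bessel terms according to $\xi=j\delta$ gives \eqref{eq:B}.

\begin{proposition}\label{prop:analytic}
If $a$ has a Weyl function $P$, then $B_\xi([a])=0$ for all $0\neq\xi\in V_0$.
\end{proposition}

\begin{proof}
The corners of $\Phi_a$ and $P$ cancel. So $u=\Phi_a-P$ is a smooth $\Gamma_L$-invariant solution of $\nabla^2u=(n-1)u$.

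Consider any cusp $e$ of $\Gamma_L\backslash\mathbb H$. If $v\perp y$, the Cauchy--Schwarz inequality in $y^\perp$ gives $|\ip ve|\leq|v|/h$. Since $\ip ve\in\ZZ$, only walls with $v\perp e$ meet the region of large $h$. These walls are vertical, and finitely many of them lie over a compact set of $x$. Hence $P=O(h)$ on a Siegel set. By Theorem \ref{thm:bruinier}, so is $u$.

The volume form is $h^{1-n}dx\,dh$ and $n\geq5$, so $u\in L^2(\Gamma_L\backslash\mathbb H)$. On a complete orbifold, $\nabla^2$ has no positive $L^2$-eigenvalue. Thus $\Phi_a=P$.

Fix $x$. By \eqref{eq:coord}, $P$ is a linear combination of $h$ and $1/h$ for large $h$. So the same is true of the Bessel series in Theorem \ref{thm:bruinier}. That series decays exponentially, hence is zero. All its Fourier coefficients therefore vanish.
\end{proof}

\section{Injectivity of the Fourier functionals}\label{sec4}

\subsection{The local statement}
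In this subsection we work over $\QQ_p$. Let $\tau$ be a smooth representation of $\Mp_2$ such that $\omega_V\otimes\tau$ factors through $G$. Put $\Theta(\tau)=(\omega_V\otimes\tau)_G$. Let $\tau[t]$ be the largest quotient of $\tau$ on which $\mathbf n(b)$ acts by $\psi(-bt)$.

Let $\Omega\subset\SO(V)$ be the image of $\Spin(V)$. Let $R\cong V_0$ be the group of Eichler transformations $E_u$, which fix $e$ and send $\xi\in V_0$ to $\xi-\ip u\xi e$. Let $d(t)\in\SO(V)$ act by $t$ on $e$, by $t^{-1}$ on $e'$, and trivially on $V_0$.

Write $J_\xi$ for the functor of coinvariants of $R$ with respect to the character $u\mapsto\psi(\ip u\xi)$. It is exact, and it commutes with $G$-coinvariants. A smooth $R$-module is the space of compactly supported sections of a sheaf on $V_0$ with stalks $J_\xi$. The same holds for $N$ and the quotients $\tau[t]$.

In the mixed model, $R$ acts trivially on the fibre at the origin, and $\beta_\xi(E_u\varphi)=\psi(\ip u\xi)\beta_\xi(\varphi)$. Also $\QQ_p^2\setminus0=N\backslash G$. So for $\xi\neq0$, the map $\varphi\mapsto(g\mapsto\beta_\xi(g\varphi))$ identifies $J_\xi\omega_V$ with the representation compactly induced from the character $\psi(bQ(\xi))$ of $N$. Thus
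\begin{equation}\label{eq:I}
I_\xi(\varphi\otimes w)=\int_{N\backslash G}\beta_\xi(g\varphi)\,[gw]\,dg
\quad\text{induces}\quad J_\xi\Theta(\tau)\cong\tau[Q(\xi)].
\end{equation}
For $\xi=0$, the same formula applies to functions vanishing at the origin. This gives Kudla's filtration \cite{Ku86}:
\begin{equation}\label{eq:kudla}
\tau[0]\longrightarrow J_0\Theta(\tau)\longrightarrow(\omega_{V_0}\otimes\tau)_G\longrightarrow0.
\end{equation}
The element $d(t)$ acts on the last term by $|t|$. On the first term it acts by $|t|^{\frac n2-2}\mathbf m(t)$, up to a scalar of modulus one. To see this, note that $\beta_0(d(t)\varphi)=|t|^{n/2}\beta_0(\mathbf m(t)^{-1}\varphi)$ up to such a scalar. The substitution $g\mapsto\mathbf m(t)g$ in the integral then contributes $|t|^{-2}$.

Write the integral \eqref{eq:I} in Iwasawa coordinates. By \eqref{eq:torus}, its integrand is locally constant, with compact support uniformly for $\xi$ near a given $\xi_0\neq0$. Hence:
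\begin{itemize}
\item[$(*)$] for $X\in\Theta(\tau)$ and $\xi_0\neq0$, there is $w\in\tau$ with $I_\xi(X)=[w]$ for all $\xi$ near $\xi_0$.
\end{itemize}

\begin{lemma}\label{lem:local}
Let $\tau$ be irreducible and unitarizable, without nonzero $N$-fixed vectors. Let $\cK\subset\Theta(\tau)$ be an $\Omega$-submodule such that $J_\xi\cK=0$ whenever $Q(\xi)\neq0$. Then $\cK=0$.
\end{lemma}

\begin{proof}
Let $X\in\cK$, let $\xi_0\neq0$ be isotropic, and take $w$ as in $(*)$. The map $Q$ is open at $\xi_0$. So $w$ has zero image in $\tau[t]$ for all small $t\neq0$. The average of $w$ over a large compact subgroup of $N$ is then a section supported at $t=0$. It is therefore $N$-fixed, hence zero. Thus $I_{\xi_0}(X)=0$.

We now have $J_\xi\cK=0$ for all $\xi\neq0$, so $R$ acts trivially on $\cK$. In particular $\cK$ embeds in $J_0\Theta(\tau)$. The conjugates of $R$ generate $\Omega$, so $d(p^2)\in\Omega$ acts trivially on $\cK$.

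The space $\tau[0]$ is finite-dimensional. By Jacquet's lemma, the action of $\mathbf m(p^2)$ on it lifts to $\tau^{K}$ for a small compact open subgroup $K$, as $\mathbf m(p^2)$ followed by the projection onto $\tau^K$. This operator has norm at most one. So the eigenvalues of $d(p^2)$ on the first term of \eqref{eq:kudla} have modulus at most $p^{4-n}<1$. On the last term $d(p^2)$ acts by $p^{-2}$. It therefore fixes no nonzero vector of $J_0\Theta(\tau)$, and $\cK=0$.
\end{proof}

\subsection{The global statement}
Fix an even lattice $\Lambda_0\subset V_0$ and put $\Lambda=(\ZZ e+\ZZ e')\oplus\Lambda_0$. Let $S$ be a finite set of primes containing those that divide $2\det\Lambda_0$. Let $\cA^S\subset\cA$ be the space of vectors spherical outside $S$, and put
\[
\cQ_S=(\omega_{V,S}\otimes\overline{\cA^S})_{G(\QQ_S)}.
\]
Tensoring with the characteristic functions of the $\Lambda_p$, $p\notin S$, defines maps $\cQ_S\to\cQ$. Every vector and every relation is unramified outside some $S$, so $\cQ=\varinjlim\cQ_S$.

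\begin{theorem}\label{thm:inj}
Let $\cK\subset\cQ$ be stable under $\Spin(V)(\QQ)$ and killed by $B_\xi$ for all $0\neq\xi\in V_0$. Then $\cK=0$.
\end{theorem}

\begin{proof}
By strong approximation and smoothness, $\cK$ is stable under $\Spin(V)(\Af)$. Let $\cK_S$ be its preimage in $\cQ_S$. We show that $\cK_S=0$.

\emph{Step 1: $J_{\xi_S}\cK_S=0$ whenever $\xi_S\in V_0(\QQ_S)$ has $t=Q(\xi_S)\in\QQ_S^\times$.}

Let $X\in\cK_S$. Apply $(*)$ at all $p\in S$ at once. It gives $f\in\cA^S$ with $I_{\xi'}(X)=[\bar f]$ for all $\xi'$ near $\xi_S$. The subseries
\[
f_1=\sum_{m\text{ near }t}c_m(f)q^m,
\]
taken over a small $S$-adic coset around $t$, is a twisted average of $f$ over a compact subgroup of $N(\QQ_S)$. By \eqref{eq:I} it suffices to prove $f_1=0$.

Let $m\in\ZZ[1/S]$ be positive and near $t$. Choose $\xi\in V_0(\Af)$ with $Q(\xi)=m$ whose $S$-component is near $\xi_S$ and whose other components are primitive in $\Lambda_{0,p}$. This is possible because $\Lambda_{0,p}$ is unimodular of rank at least three, and so contains a hyperbolic plane. By \eqref{eq:torus}, the integrand defining $B_\xi(X)$ is supported on $N(\QQ_p)G(\ZZ_p)$ at each $p\notin S$. Hence
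\[
B_\xi(X)=\overline{c_m(f)}.
\]
By the theorems of Hasse--Minkowski and Witt, there are $\xi_0\in V_0$ and $h\in\SO(V_0)(\Af)$ with $h\xi=\xi_0$. Then $B_\xi(X)=B_{\xi_0}(hX)$. This is zero if $h$ has trivial spinor norm.

We may multiply $h$ on the left by the adelic stabilizer of $\xi_0$. If $n\geq6$, then $\xi_0^\perp\subset V_0$ has dimension at least three. The spinor norm of the stabilizer is then surjective, and we are done.

Let $n=5$. The spinor norms of the stabilizer are now the norms of the finite ideles of an imaginary quadratic field $E$, the discriminant field of $\xi_0^\perp$. We may also multiply $h$ on the left by $\SO(V_0)(\QQ)$, changing $\xi_0$. The spinor norms of this group are all positive rational numbers \cite[101:8]{OM}. By class field theory, these two groups of spinor norms generate a subgroup of index two in $\Af^\times$. Finally, for $p\notin S$ we may multiply $h$ on the right by $\SO(\Lambda_{0,p})$, which fixes $X$ and has every unit as a spinor norm.

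If $\operatorname{ord}_pm$ is odd for some $p\notin S$, then $p$ ramifies in $E$, and these units supply the missing class. Thus $c_m(f)=0$ for such $m$. So $f_1$ is a cusp form of weight $7/2$ supported on finitely many square classes. By a theorem of Vign\'eras \cite{Vi}, a nonzero congruence form of half-integral weight with this property has weight $1/2$ or $3/2$. Hence $f_1=0$.

\emph{Step 2: removing one prime at a time.}

We claim that $J_{\xi_{S'}}\cK_S=0$ for all $S'\subset S$ and all $\xi_{S'}$ with $Q(\xi_{S'})\in\QQ_{S'}^\times$. Step 1 is the case $S'=S$. Suppose the claim holds for $S'\cup\{p\}$, where $p\notin S'$. We have $J_{\xi_{S'}}\cQ_S=\Theta(\tau)$ at the prime $p$, with
\[
\tau=\bigl(J_{\xi_{S'}}\omega_{V,S\setminus p}\otimes\overline{\cA^S}\bigr)_{G(\QQ_{S\setminus p})}.
\]
As an $\Mp_2(\QQ_p)$-module, $\tau$ is a quotient of a sum of copies of $\overline{\cA^S}$. It is thus a direct sum of representations $\tau_i$ as in Lemma \ref{lem:local}. By induction and exactness, the projection of $J_{\xi_{S'}}\cK_S$ to each $\Theta(\tau_i)$ satisfies the hypothesis of that lemma, and so is zero. This proves the claim. For $S'=\varnothing$ it says that $\cK_S=0$.
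\end{proof}

\begin{corollary}\label{cor:zero}
If a datum $a$ has a Weyl function, then $[a]=0$ in $\cQ$.
\end{corollary}

\begin{proof}
Let $\cK$ be the span of all such classes, for all even lattices in $V$. It is stable under $\rO^+(V)(\QQ)$, by transport of structure. Now apply Proposition \ref{prop:analytic} and Theorem \ref{thm:inj}.
\end{proof}

\section{Weyl functions as Borcherds lifts}\label{sec5}

\subsection{Passing to a sublattice}
In this subsection $L$ may have signature $(1,n-1)$ or $(2,n)$, and $V=L\otimes\QQ$. Let $Y$ be the set of finite adelic points of a linear subspace of $V$. Call $(m,\gamma)$ \emph{empty} if $\gamma+\widehat L$ contains no $v\in Y$ with $Q(v)=m$.

A datum $a$ of $L$ gives a datum $a^\uparrow$ of any sublattice $L'$ of finite index. Namely, $a^\uparrow(m,\gamma)=a(m,\gamma+L)$ if $\gamma\in L^\vee/L'$, and $a^\uparrow(m,\gamma)=0$ otherwise. Clearly $\mu_{a^\uparrow}=\mu_a$.

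\begin{proposition}\label{prop:dual}
Suppose that $\ell_a(T_L)=0$ for every $\cG$-map $T\colon\omega_V\to\cA$ supported on $Y$. Then there are a sublattice $L'$ of finite index and a datum $b\geq0$ of $L'$, supported on empty pairs, such that $a^\uparrow+b$ is a principal part.
\end{proposition}

\begin{proof}
Put $L_j=j!\,L$. Let $\Sigma_j\subset\Cusp(L_j)$ be the space of forms whose coefficients vanish on the empty pairs. Restriction of equivariant maps makes $(\Sigma_j)$ an inverse system.

An element of its limit is an $\Mp_2(\ZZ)$-map $T\colon\omega_V\to\cA$ such that $c_m(T\varphi)=0$ whenever $\varphi$ vanishes on $Y\cap Q^{-1}(m)$. In particular $T$ is supported on $Y$. The function $\mathbf n(t)\varphi-\psi(tm)\varphi$ vanishes on $Q^{-1}(m)$, so $T$ commutes with $N(\QQ)$. The groups $\Mp_2(\ZZ)$ and $N(\QQ)$ generate $\Mp_2(\QQ)$. Hence $T$ is a $\cG$-map.

The spaces $\Sigma_j$ are finite-dimensional. So for large $j$, the image of $\Sigma_j$ in $\Sigma_1$ equals the image of the limit. Put $L'=L_j$. Then $\ell_{a^\uparrow}$ kills $\Sigma_j$, so it lies in the span of the coefficient functionals of the empty pairs.

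It remains to arrange the signs, which we do by a sign change argument (compare \cite{BM19}). Suppose that $f\in\Cusp(L')$ has real coefficients that are nonnegative on all empty pairs. The set $Q((\gamma+\widehat{L'})\cap Y)$ is compact. So each empty pair $(m,\gamma)$ lies in an arithmetic progression of empty pairs. The corresponding subseries of $f_\gamma$ is a cusp form with nonnegative coefficients. It tends to zero as $\tau\to0$ along the imaginary axis, so it vanishes.

By the separation theorem, the convex cone generated by the empty functionals is their whole real span. All our functionals are rational, by Theorem \ref{thm:serre}. So $-\ell_{a^\uparrow}=\ell_b$ for a rational $b\geq0$ supported on empty pairs, which we may symmetrize in $\gamma$. Now apply Theorem \ref{thm:serre} to $a^\uparrow+b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By Corollary \ref{cor:zero} and \eqref{eq:pair}, Proposition \ref{prop:dual} applies with $Y=V(\Af)$. We have $\mu_b=0$, so we may take $a'=a^\uparrow+b$.
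\end{proof}

\subsection{Descent to the original lattice}
Let $\widetilde\rO(L_p)$ be the kernel of the action of $\rO(L_p)$ on $L_p^\vee/L_p$. Two primitive vectors of $L_p^\vee$ with the same norm and the same class modulo $L_p$ lie in one $\widetilde\rO(L_p)$-orbit. This consequence of Kneser's extension theorem holds for all $p$; see \cite[Lem.~3.1]{LY}.

\begin{lemma}\label{lem:gen}
The $\widetilde\rO(L_p)$-invariants in $\cS(V(\QQ_p))$ are generated under $\Mp_2(\QQ_p)$ by the functions $\varphi_\gamma$, $\gamma\in L_p^\vee/L_p$.
\end{lemma}

\begin{proof}
Let $\varphi$ be invariant. After subtracting $\varphi(0)\varphi_0$, it is supported on finitely many shells $p^jL_p^\vee\setminus p^{j+1}L_p^\vee$. Using the $\mathbf m(p^j)$, we reduce to the case where it is supported on the primitive vectors. There it is a locally constant function of $Q(v)$ and $v+L_p$. So it is a linear combination of functions $\mathbf n(b)\varphi_\gamma^{\rm prim}$, where $\varphi_\gamma^{\rm prim}$ is the restriction of $\varphi_\gamma$ to the primitive vectors. Finally,
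\[
\varphi_\gamma^{\rm prim}(v)=\varphi_\gamma(v)-\sum_{p\gamma'=\gamma}\varphi_{\gamma'}(v/p).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $\mathcal M$ be the $\cG$-module of scalar weakly holomorphic forms of weight $2-k$ on congruence subgroups. For $v\in V(\Af)$ with $m=Q(v)\in\QQ_{>0}$, define a $G(\Af)$-invariant functional on $\omega_V\otimes\mathcal M$ by
\[
D_v(\varphi\otimes F)=\int_{N(\Af)\backslash G(\Af)}(g\varphi)(v)\,c_{-m}(gF)\,dg.
\]
Only finitely many orbits $\mathbf m(s)G(\widehat\ZZ)$ contribute. Indeed, $\varphi$ bounds the denominator of $s$, and the poles of $F$ bound its size.

Let $F'\in\Mod^!(L')$ have principal part $a'=a^\uparrow+b$, as above. The vector $X'=\sum_\gamma\varphi_\gamma\otimes F'_\gamma$ is $G(\widehat\ZZ)$-fixed. The orbit of $\mathbf m(s)$ carries the factor $s^2\cdot s^{-n/2}\cdot s^{k-2}=s$. Since $b$ is supported on empty pairs,
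\[
D_v(X')=\sum_{s\in\QQ_{>0}}s\,a'(s^2m,sv)=\sum_{s\in\QQ_{>0}}s\,a(s^2m,sv).
\]
Here a term is zero when $sv$ is outside the relevant dual lattice.

The right side is invariant under $\prod_p\widetilde\rO(L_p)$. So averaging $X'$ over these groups, for the finitely many $p$ dividing $[L:L']$, changes no $D_v$. By Lemma \ref{lem:gen}, the average is a sum of terms $g\varphi_\gamma\otimes F$ with $g\in\cG$ and $\gamma\in L^\vee/L$. Replace each term by $\varphi_\gamma\otimes g^{-1}F$, and then average over $G(\widehat\ZZ)$. Again no $D_v$ changes.

The result is the vector attached to a form in $\Mod^!(L)$. Its principal part $a''$ satisfies
\[
\sum_{s>0}s\,\mu_{a''}(sv)=\sum_{s>0}s\,\mu_a(sv)\qquad(v\in V).
\]
These are linear equations over $\QQ$, so they also have a solution with rational coefficients. They say that $a''$ and $a$ prescribe the same corners. By uniqueness of Weyl functions, the lift of this form is $P$.
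\end{proof}

\subsection{Locally split lattices}
The local condition in Theorem \ref{thm:main}(3) is the one used for definite lattices in \cite{Mu24,HLMY}. There it enters through Hecke operators. We use positivity on the Bruhat--Tits tree.

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
By Corollary \ref{cor:zero} and Theorem \ref{thm:serre}, it suffices to show the following. If $f\neq0$, then $X=X_f$ has nonzero class in $\cQ_S$ for all large $S$.

The double coset of $\mathbf m(p^j)$, $j\geq0$, has volume $O(p^{2j})$. On it, the matrix coefficients of $\omega_V$ are $O(p^{-jn/2})$. So
\[
Z(X')=\int_{G(\QQ_S)}(gX',X)\,dg
\]
converges absolutely and defines a functional on $\cQ_S$. We show that $Z(X)>0$.

At each $p\in S$, use the mixed model attached to a hyperbolic plane in $L_p$. Then $X=\mathbf 1_{\ZZ_S^2}\otimes u$, where $u\neq0$ is fixed by $G(\ZZ_S)$. Hence
\[
(gX,X)=(gu,u)\prod_{p\in S}p^{-\operatorname{dist}(o,g_po)/2},
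\]
where $o$ is the base vertex of the tree. The function $(gu,u)$ is positive definite. It decays like $\prod_pp^{-j_p(n-2)/2}$, so it is square integrable. By Godement's theorem \cite[13.8.6]{Di}, it equals $(g\eta,\eta)$ for some $\eta\in L^2(G(\QQ_S))$. This $\eta$ is $G(\ZZ_S)$-fixed.

Let $A$ be the adjacency operator of the tree, so that $\|A\|=2\sqrt p$. For $0<r<p^{-1/2}$, a direct computation shows that the kernel $r^{\operatorname{dist}}$ is
\[
(1-r^2)(1+pr^2-rA)^{-1}.
\]
The spectrum of $1+pr^2-rA$ lies in $(0,4]$. So this kernel is a bounded operator, and it is at least $\frac18$. It follows that
\[
\int_{G(\QQ_S)}(g\eta,\eta)\prod_{p\in S}r_p^{\operatorname{dist}(o,g_po)}\,dg\geq8^{-|S|}(u,u).
\]
Let $r_p\to p^{-1/2}$. Dominated convergence gives $Z(X)>0$.
\end{proof}

\section{Heegner divisors at a zero-dimensional cusp}\label{sec6}

\subsection{Local equations and Weyl functions}
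Let the cusp $c$ be given by a primitive isotropic vector $\epsilon\in M$. Write $M\otimes\QQ=(\QQ\epsilon+\QQ\epsilon')\oplus V$, with $\epsilon'$ isotropic and $\ip\epsilon{\epsilon'}=1$. Then $L=(M\cap\epsilon^\perp)/\ZZ\epsilon$ is an even Lorentzian lattice in $V$. The tube domain $V_\RR+iC$ is identified with $\mathbf D$ by $z\mapsto Z=\epsilon'+z+Q(z)\epsilon$.

If $w\perp Z$, the Cauchy--Schwarz inequality gives $\ip w\epsilon^2\leq|w|^2/\ip yy$. So for any datum, only components $w^\perp$ with $w\perp\epsilon$ meet the region $\ip yy\gg0$.

A datum $a$ of $M$ induces a datum $\bar a$ of $L$. By definition, $\bar a(m,\bar\gamma)$ is the sum of the $a(m,w+M)$ over all $w\in(M^\vee\cap\epsilon^\perp)/\ZZ\epsilon$ lying above a fixed representative of $\bar\gamma$.

The next lemma is the analogue, at a zero-dimensional cusp, of the local obstruction in \cite{BF01}.

\begin{lemma}\label{lem:cartier}
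If $H_a$ is $\QQ$-Cartier at $c$, then $\bar a$ has a Weyl function.
\end{lemma}

\begin{proof}
Let $\phi$ be a rational function with divisor $\nu H_a$ near $c$, where $\nu a$ is integral. On the tube domain, $\phi$ is periodic in $x$. Let $\mathcal R(y)$ be the mean of $\log|\phi(x+iy)|$ over $x$.

Let $B\subset\mathbb H$ be a ball. For large $s_0$, the set $\{x+isy:y\in B,\ s>s_0\}$ maps into any given neighbourhood of $c$. On this set, $\phi$ is a periodic holomorphic unit times the finite product
\[
\prod_w\bigl(1-\bfe(\ip wZ)\bigr)^{\nu\mu_a(w)}.
\]
Here $w$ runs, up to sign, over the elements of $(M^\vee\cap\epsilon^\perp)/\ZZ\epsilon$ whose image $v\in V$ has a wall meeting $B$.

The logarithm of the modulus of a unit is pluriharmonic, so its mean over $x$ is affine in $y$. By Jensen's formula, the mean of $\log|1-\bfe(\ip wZ)|$ is $\pi(|\ip vy|-\ip vy)$. Hence
\[
P(y)=-\lim_{s\to\infty}\frac{\mathcal R(sy)}{2\pi\nu s}
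\]
exists. Over $B$ it is a linear function minus $\frac14\sum_v\mu_{\bar a}(v)|\ip vy|$, summed over the walls that meet $B$. The function $\mathcal R$ is invariant under the linear parts of the stabilizer of $\epsilon$, which have finite index in $\rO^+(L)$. So $P$ is a Weyl function.
\end{proof}

\subsection{The local--global principle}
We recall \cite[Thm.~13.3]{Bo98}. A form $F\in\Mod^!(M)$ with integral coefficients and principal part $a$ gives a meromorphic modular form with divisor $H_a$. Its multiplier has finite order. If $M=U\oplus L$, its expansion at the cusp of $U$ on a chamber $\mathcal W$ is, up to a constant,
\[
\bfe(\ip\rho z)\prod_{\beta\in L^\vee,\ \ip\beta{\mathcal W}>0}\bigl(1-\bfe(\ip\beta z)\bigr)^{c_F(-Q(\beta),\beta)},
\]
where $\ip\rho\cdot$ is the Borcherds lift of $F$ on $\mathcal W$.

\begin{proof}[Proof of Theorem \ref{thm:cusp}]
Assume (1). By Lemma \ref{lem:cartier} and Corollary \ref{cor:zero}, $[\bar a]=0$.

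Let $T\colon\omega_{M\otimes\QQ}\to\cA$ be a $\cG$-map supported on $Y=\epsilon^\perp(\Af)$. In the mixed model $\cS(\Af^2)\otimes\omega_V$, its support in $\Af^2$ lies in a coordinate axis. The support is also $G(\Af)$-stable, so it is contained in the origin. Thus
\[
T\varphi=T'\Bigl(\int\varphi(r\epsilon+\cdot)\,dr\Bigr)
\]
for a $\cG$-map $T'\colon\omega_V\to\cA$. By \eqref{eq:pair}, $\ell_a(T_M)=\ell_{\bar a}(T'_L)=0$.

Proposition \ref{prop:dual} now gives a sublattice $M'$ and a principal part $a^\uparrow+b$, with $b\geq0$ and $\mu_b=0$ on $\epsilon^\perp$. After clearing denominators, we obtain a Borcherds product with divisor $\nu H_a+\nu H_b$. The divisor $H_b$ is effective and misses the region $\ip yy\gg0$. This proves (2) and the last assertion.

Conversely, assume (2). A power of $\Psi$, viewed as a function of $z$, is invariant under a subgroup of finite index in the stabilizer of $\QQ\epsilon$. Its norm is a meromorphic function on a neighbourhood of $c$ minus the boundary \cite[Ch.~III]{AMRT}. Its divisor is a multiple of $H_a$. The compactification is normal and the boundary has codimension at least two, so this function extends meromorphically. Hence $H_a$ is $\QQ$-Cartier at $c$.
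\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pic}]
The map to the class group of the local ring is surjective. Its kernel consists of the classes that are $\QQ$-Cartier at $c$, and it contains $\lambda$. By \cite{BLMM}, as completed in \cite{LY}, every class is a combination of $\lambda$ and some $H_a$.

Suppose that $H_a$ is $\QQ$-Cartier at $c$. Here $M=U\oplus L$ and $\bar a=a$, and $L$ splits a hyperbolic plane. By Lemma \ref{lem:cartier} and Theorem \ref{thm:main}(3), $a$ is a principal part. The associated Borcherds product shows that $H_a\in\QQ\lambda$.
\end{proof}

\subsection{Reflection groups}

\begin{proof}[Proof of Corollary \ref{cor:refl}]
In both cases $\Delta$ is stable under a subgroup $\Gamma\subset\rO^+(L)$ of finite index. Hence $\Delta$ spans $V$, and so do the simple roots. The Weyl vector of each chamber is therefore unique. Define $P(y)=\ip{w\rho}y$ on the $w$-translate of the chosen chamber, for $w\in W$. Then $P$ is $\Gamma$-invariant. Since $s_\alpha\rho=\rho+\alpha$ for simple $\alpha$, its corners are those of $-\frac14\sum_{\alpha\in\Delta}|\ip\alpha y|$.

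(1) Let $v\in L^\vee$ be primitive, with $Q(v)=m>0$ and class $\gamma$. The reflection in $v$ preserves $L$ if and only if $1/m$ is an integer killing $\gamma$. The primitive root is then $\operatorname{ord}(\gamma)v$. Put $t(m,\gamma)=\operatorname{ord}(\gamma)$ for these finitely many pairs, and $t=0$ otherwise. Define
\[
a(m,\gamma)=\sum_{j\geq1}\operatorname{M\ddot ob}(j)\,j\,t(j^2m,j\gamma).
\]
M\"obius inversion gives $\sum_jj\,a(j^2m,j\gamma)=t(m,\gamma)$. So $P$ is a Weyl function for the datum $a$ of $L$, and Theorem \ref{thm:main}(1) applies.

(2) The characteristic function of $\Delta$ is $\mu_a$ for a datum $a\geq0$ of a sublattice of $L$, and $P$ is its Weyl function. Theorem \ref{thm:main}(2) gives a form on some $L'$ with nonnegative principal part and the same function $\mu_a$. Let $F$ be $\nu$ times this form, where $\nu$ clears denominators. Its Borcherds product on $U\oplus L'$ is holomorphic. Its Weyl vector is $\nu\rho$, by uniqueness of Weyl functions. This gives the stated expansion.

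Finally, consider a symmetrizable hyperbolic Kac--Moody algebra. Its simple roots $\alpha_i$ form a basis of $V$, so a Weyl vector exists. Its real roots have finitely many norms. By \cite[Prop.~5.10]{Kac}, they are the vectors $\alpha=\sum k_i\alpha_i$ of the root lattice with $Q(\alpha)>0$ and $k_iQ(\alpha_i)/Q(\alpha)\in\ZZ$ for all $i$. These are congruence conditions, so (2) applies.
\end{proof}

\end{document}
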